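\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\CM}{\overline{\mathcal M}}
\newcommand{\ee}{\mathbf e}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb Z)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Coeff}{Coeff}

\title{\bf Counting Curves of Arbitrary Fiber Degree\\ in Elliptic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
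\maketitle

\begin{abstract}
We give a closed formula for the family GW invariants of the elliptic surfaces $E(n)$, $n\ge2$, with point constraints, in every genus and every class of positive fiber degree. Along the way we prove the Oberdieck--Pandharipande multiple cover formula for all descendent invariants of $K3$ surfaces.
\end{abstract}

Let $E(n)\to\PP^1$ be an elliptic surface with fiber class $f$ and a section $s$ of square $-n$. Lee \cite{L1} defined family GW invariants of $E(n)$ for every class $A$ whose fiber degree $k=A\cdot f$ is positive. In genus $g$ they take $g-(k-1)(n-2)$ point constraints. In \cite{L2} he evaluated them for the classes $s+jf$. Here we remove the restriction on the class.

Write $\ee(x)=e^{2\pi ix}$ and $q=\ee(\tau)$, and put
\[
\Delta=q\prod_{j\ge1}(1-q^j)^{24},\qquad P=\sum_{j,w\ge1}jw^2q^{jw},\qquad
\varphi(\xi,\zeta)=\frac{6}{(2\pi)^4}\sum_{(i,j)\ne(0,0)}\frac{1-\xi^i\zeta^j}{(i+j\tau)^4},
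\]
where $|\xi|=|\zeta|=1$. By the Lipschitz formula,
\begin{equation}\label{phi}
\varphi(1,\zeta)=\sum_{j,w\ge1}w^3(2-\zeta^j-\zeta^{-j})\,q^{jw},
\end{equation}
while for rational $0<x<1$ the function $\varphi(\ee(x),\zeta)$ is a Puiseux series in $q$ with leading term $x^2(1-x)^2/4$. Let $\G_k$ be the set of triples of integers $G=(a,b,d)$ with $ad=k$ and $0\le b<d$. For $G\in\G_k$ let
\[
\Psi_G=\frac1k\Big(\frac1\Delta\prod\varphi(\xi,\zeta)\Big)^{1/2}.
\]
The product runs over the $k-1$ pairs $(\xi,\zeta)\neq(1,1)$ with $\xi^a=1$ and $\zeta^d=\xi^b$. The square root is the Puiseux series with positive leading coefficient.

\begin{theorem}\label{main}
Let $n\ge2$ and $A=ks+jf+w\in H_2(E(n);\Z)$, where $k>0$ and $w$ is orthogonal to $s$ and $f$. For $m\ge0$ and $g=m+(k-1)(n-2)$,
\begin{equation}\label{formula}
GW^{\mathcal H}_{A,g}(E(n))(pt^m)=\sum_{\substack{G=(a,b,d)\in\G_k\\ a\mid w}}
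\frac{a^{2g-3+2m}}{d}\;\ee\Big(\frac{bj}{a}\Big)\,
\Coeff_{q^{A^2/2a^2}}\Big[\frac{P^m\,\Psi_G^{\,n-2}}{\Delta}\Big].
\end{equation}
\end{theorem}

For $k=1$ the bracket is $P^g\Delta^{-n/2}$, and we recover the main theorem of \cite{L2}. For $K3=E(2)$ we allow arbitrary constraints. Let $\langle\ \rangle_{g,A}$ denote the reduced invariants and $\deg$ the complex degree of a cohomology class.

\begin{theorem}\label{mcf}
Let $A$ be an effective class on a projective $K3$ surface $S$. For each $a\mid A$ let $\phi_a$ be a graded isomorphism from the ring $H^*(S;\Q)$ to that of a $K3$ surface, which preserves $pt$ and takes $A/a$ to a primitive effective class. Then
\[
\Big\langle\alpha;\prod_i\tau_{j_i}(\gamma_i)\Big\rangle_{g,A}
=\sum_{a\mid A}a^{2g-3+\sum\deg\gamma_i}
\Big\langle\alpha;\prod_i\tau_{j_i}(\phi_a\gamma_i)\Big\rangle_{g,\phi_a(A/a)}
\]
for all homogeneous $\gamma_1,\dots,\gamma_r$ and all tautological classes $\alpha$ on $\CM_{g,r}$ (with $\alpha=1$ in the unstable range). Terms with $(A/a)^2<-2$ are zero.
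\end{theorem}

Theorem~\ref{mcf} was conjectured by Oberdieck and Pandharipande \cite[Conjecture C2]{OPa1}. The primitive invariants on its right side are known from \cite{BL,MPT}. For imprimitive classes, the genus zero case is the Yau--Zaslow formula \cite{LL,KMPS} and the case $\alpha=\lambda_g$ is the Katz--Klemm--Vafa formula \cite{PT}. Bae and Buelles \cite{BB} proved low genus cases in divisibility two, and expressed the conjecture through a Hecke operator of the ``wrong'' weight. Recently Oberdieck and Pandharipande \cite{OPa2} proved it for the constraints $\lambda_{g-m}\,pt^m$, which includes the case $n=2$ of Theorem~\ref{main}. They also derived the full statement from a conjectural GW/PT correspondence. Our proof is unconditional and uses no sheaf counting. For abelian surfaces, see \cite{BC}. For $n\ge3$ we know of no earlier formula beyond fiber degree one.

As in \cite{L2}, the main tool is a sum formula. The degeneration we use was applied to primitive classes on $K3$ in \cite{MPT}. In higher fiber degree it computes only sums of invariants over rim tori. For $K3$, however, this summation corrects the weight of the Hecke operator, and the modularity theorem of Oberdieck and Pixton \cite{OPi2} for $E(1)$ then forces the multiple cover formula. For $n\ge3$ we arrange the relative invariants into a Frobenius algebra, in the manner of \cite{BP}, and evaluate the relevant characters on symplectic mapping tori. The shape of the answer was suggested by the equilibria of the elliptic Calogero--Moser potential \cite{Do}, which are also indexed by $\G_k$.

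Section 1 collects the facts we need about family invariants, and Section 2 reduces Theorem~\ref{main} to four formulas. The sum formula is proved in Section 3 and Theorem~\ref{mcf} in Section 4. Sections 5 and 6 treat the Frobenius algebra and the mapping tori. The four formulas are proved in Sections 7 and 8.

\section{Family Invariants and Monodromy}

We identify homology with cohomology by Poincar\'e duality. As is customary, we identify the symplectic and algebraic constructions of GW invariants where both apply (cf.\ \cite{LT}). We use the sum formula \cite{IP2,LR,Li} in its usual form, in which classes differing by rim tori are added together. Throughout, $n\ge2$.

The family invariants count maps that are holomorphic for some member of a family of almost complex structures parameterized by $H^{2,0}\cong\C^{n-1}$. For $A\cdot f>0$ they are deformation invariant \cite[Proposition 4.5]{L1}. If $A$ also has type $(1,1)$, all these maps have parameter zero \cite[Theorem 2.4]{L1}. We write $\langle D\rangle_A$ for the invariant with constraints $D$, the genus being fixed by the dimension.

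\begin{lemma}\label{family}
Let $S_t$, $t\in(\C^{n-1},0)$, be a holomorphic family of surfaces deformation equivalent to $E(n)$, and let $A\cdot f>0$. Suppose that the $(0,2)$-part of $A$ vanishes transversally at $t=0$. Then $\langle D\rangle_A$ is the virtual count of stable maps of class $A$ to the fibers of this family.
\end{lemma}

\begin{proof}
Describe both families by Beltrami forms on $S_0$ and interpolate linearly. It suffices to show that no intermediate family has a solution with small $t\ne0$.

Let $u$ be holomorphic for a small Beltrami form $\mu$, and let $\eta\in H^{2,0}$. Then $0=\int u^*\eta$ equals a fixed multiple of $\int u^*(\mu\lrcorner\,\eta)$, up to $O(|\mu|^2|\eta|)$. For the family of \cite{L1}, the linear term is a definite Hermitian form in $(t,\eta)$, proportional on the diagonal to $\int|\eta|^2|du|^2$. It is uniformly definite near the compact moduli space of $S_0$, because no canonical divisor contains a curve of class $A$. For the family $S_t$, the linear term is the Kodaira--Spencer class paired with $A$ and $\eta$. This pairing is nondegenerate, so a linear change of $t$ makes it definite with the same sign. Every convex combination is then definite, which forces $t=0$.
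\end{proof}

For $n=2$ these are therefore the reduced invariants.

View $E(n)$ as the fiber sum of $V\times\PP^1$, where $V$ is an elliptic curve, with $n$ copies of the rational elliptic surface $R=E(1)$. The copies of $R$ provide a sublattice $L=E_8^n$ orthogonal to $s$ and $f$. For $v\in L$ write $v^2=-2Q(v)$. Put $H_0=\Z s\oplus\Z f\oplus L$. The rim tori span a primitive isotropic sublattice $I\subset H_0^\perp$ of rank $2n-2$.

For $A=ks+jf+w$, let $e$ be the largest divisor of $k$ that divides $w$. Call $(k,\,e,\,j\bmod e,\,A^2)$ the \emph{type} of $A$.

\begin{lemma}\label{type}
The invariant $\langle pt^m\rangle_A$ depends only on the type of $A$. A function $N$ of the type is determined by the sums $\sum_{\iota\in I/kI}N(A+\iota)$ with $A\in H_0$.
\end{lemma}

\begin{proof}
By L\"onne \cite{Lo}, the monodromy group contains all isometries of real spinor norm one that fix $f$. Writing $A=eA'+j_0f$ with $0\le j_0<e$ reduces the first claim to the case $e=1$. The lattice $\{s,f\}^\perp$ is even and unimodular and contains two hyperbolic planes. Eichler transvections change $w$ by $k$ times any vector of this lattice, so we can make $w$ primitive. Eichler's criterion then moves $w$ to $u_1+hu_2$, where $u_1,u_2$ is a hyperbolic basis. One more transvection achieves $0\le h<k$. Now $A^2$ determines $h$ and $j$.

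Every type occurs in $H_0$, because $Q$ takes all positive values on primitive vectors of $E_8^2$. For $A\in H_0$, the class $A+\iota$ has the type of $A$ if $\iota\in eI$, and has smaller $e$ otherwise. The second claim follows by induction on $e$.
\end{proof}

\section{Outline of the Computation}

Fix $k>0$ and put $\hat s=s+\frac n2f$. Let $(\ ,\ )$ be the positive definite form on $L$, and let $z=(z_1,\dots,z_n)\in L\otimes\C$. Define
\[
Z_n(D)=\sum_{A=k\hat s+xf+v\in H_0}\ \sum_{\iota\in I/kI}\langle D\rangle_{A+\iota}\;q^x\,\ee((v,z)),
\qquad
\Theta_n(\tau,z)=\sum_{v\in L}q^{Q(v)}\ee((v,z)).
\]
For $G=(a,b,d)\in\G_k$ put $\tau_G=(a\tau+b)/d$. A Puiseux series is evaluated at $\tau_G$ by the substitution $q^h\mapsto\ee(h\tau_G)$.

In Section 7 we find series $c_G$ and $\lambda_G$, independent of $n$ and $m$, such that
\begin{align}
Z_n(pt^m)&=k^{2n-2}\sum_{G\in\G_k}c_G\,\lambda_G^{\,n}\,\big(a^4P(\tau_G)\big)^m\,\Theta_n(\tau_G,az),\label{F1}\\
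c_G\lambda_G^2&=\big(k\,a^4\,\Delta(\tau_G)\big)^{-1},\label{F2}\\
c_G^{-1}&=k\,a^{4k-4}\,\Delta(\tau_G)\,\Psi_G(\tau_G)^2.\label{F3}
\end{align}
The last two give $\lambda_G=s_G(-1)^{bd}a^{2k-4}\Psi_G(\tau_G)$ for some sign $s_G$. Section 8 shows that
\begin{equation}\label{F4}
s_G=1.
\end{equation}
Theorem~\ref{main} is then a consequence of the following.

\begin{prop}\label{reduce}
Formulas \eqref{F1}--\eqref{F3} imply \eqref{formula} with the term of $G$ multiplied by $s_G^n$.
\end{prop}

\begin{proof}
Put $F_G=P^m\Psi_G^{n-2}/\Delta$. The term of $G$ in \eqref{F1} is
\[
s_G^n\,(-1)^{bdn}\,d^{2n-3}\,a^{2g-3+2m}\,F_G(\tau_G)\,\Theta_n(\tau_G,az).
\]
Its coefficient of $q^x\ee((v,z))$ vanishes unless $a\mid v$. If $a\mid v$, it comes from the term $q^h$ of $F_G$ with $h=xd/a-Q(v/a)=A^2/2a^2$. Since $j=x+kn/2$, it carries the phase $(-1)^{bdn}\ee(bx/a)=\ee(bj/a)$.

When $a\mid v$, exactly $d^{2n-2}$ elements $\iota\in I/kI$ satisfy $a\mid v+\iota$; otherwise none do. So the two sides of the asserted formula have the same sums over $I/kI$. Both are functions of the type, and Lemma~\ref{type} applies.
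\end{proof}

\section{Degeneration and the Sum Formula}

Let $\mathcal C\to B$ be a family of rational curves over a small disk with coordinate $u$. We take $\mathcal C$ smooth, with central fiber a line to which $n$ other lines are attached. Weierstrass data of degree $0$ on the central line and degree $1$ on the others extend over $\mathcal C$. They give a semistable degeneration of $E(n)$ to
\[
X_0=(V\times\PP^1)\cup R_1\cup\dots\cup R_n,
\]
with double curves $V_1,\dots,V_n\cong V$. We choose all elliptic fibers irreducible. The kernel of $H_2(E(n))\to H_2(X_0)$ is $I$. The classes in $H_0\oplus I$ extend to cohomology classes of the total space. Those in $I$ come from $\bigoplus H^1(V_i)$ in the Mayer--Vietoris sequence, so they vanish on every component of $X_0$.

For each $i<n$, cut the base along a circle on the $i$-th attached line around its node. Reglue the fibration by the translation $\exp(t_i\partial)$, where $\partial$ generates the Lie algebra of the fibers. This gives a proper family
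\[
\X\to B\times T,\qquad T=\C^{n-1}.
\]
Its fiber over $(0,t)$ has the same components as $X_0$, with the gluing along $V_i$ translated by $t_i$. We identify $I$ with the period lattice in $T$, so that $T/I=V^{n-1}$.

\begin{prop}[Sum Formula]\label{sum}
Let $A\in H_0$ have fiber degree $k>0$. Let $D$ consist of descendents of classes on $\X$ and a class from $\CM_{g,r}$. Then $\sum_{\iota\in I/kI}\langle D\rangle_{A+\iota}$ is given by the usual sum formula for $X_0$ and the class $A$, with one change. For $i<n$, the diagonal of $V^\ell\times V^\ell$ that matches the $\ell$ contact points on $V_i$ is replaced by the cycle
\[
V^\ell\times V\to V^\ell\times V^\ell,\qquad (y,t)\mapsto\big(y,\ y+(t,\dots,t)\big).
\]
\end{prop}

\begin{proof}
On the fibers over $u=0$ we have $H^1(\OO)=0$ and
\[
H^2(\OO)=\Big(\bigoplus H^1(\OO_{V_i})\Big)\Big/H^1(\OO_V)\cong T .
\]
Hence the groups $H^2(\OO)$ form a vector bundle of rank $n-1$ over the base. Each $C\in H^2(\X;\Z)$ defines a holomorphic section $o_C$ of it, which vanishes exactly where $C$ is the class of a line bundle. Translation by $t$ changes a line bundle of degree $k$ on $V$ by $kt\in\mathrm{Pic}^0(V)$. So, with suitable signs,
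\[
o_{A+\iota}(0,t)=o_A(0,0)+kt+\iota .
\]
Thus $o_{A+\iota}$ vanishes transversally along a section $B_\iota$ over a small disk. As $\iota$ runs through $I/kI$, the point $B_\iota(0)$ runs through $k^{2n-2}$ distinct points of $V^{n-1}$. Relative maps to the components of total class $A$ can be matched only at these points, since their images then define a line bundle.

Consider stable maps to the expanded fibers of $\X$, in the sense of \cite{Li}, over a small neighborhood of $B_\iota(0)$. Fix their class in $H_2(\X)$ to be that of $A$. On a smooth fiber such a map has class $A+\iota'$ with $o_{A+\iota'}=0$. The sections $o_{\iota'-\iota}$ form a lattice in $H^2(\OO)$ and $o_{A+\iota}$ is small, so $\iota'=\iota$. Therefore the moduli space is supported over $B_\iota$.

Over $B_\iota$ the family is projective, because the line bundle of class $A+\iota$ is ample on the elliptic fibers. So the moduli space is proper over the disk. This is all that projectivity is needed for. The obstruction theory relative to $B\times T$, and its splitting over $u=0$, involve only an infinitesimal neighborhood of $B_\iota$, as with the algebraic twistor families of \cite{KT}.

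The virtual count is thus independent of $u$. For $u\ne0$ it is $\langle D\rangle_{A+\iota}$, by Lemma~\ref{family}. For $u=0$, the splitting of \cite{Li} expresses it as a sum over graphs, with the usual multiplicities. Each term is the product of the relative virtual classes of the components with $[T]$, intersected with the diagonals near $B_\iota(0)$. Summing over $\iota$ replaces these neighborhoods by all of $V^{n-1}$, which is the assertion.
\end{proof}

\section{The Multiple Cover Formula}

We use three known results. Quasimodular and quasi-Jacobi forms may have mixed weight unless a weight is stated.

\begin{itemize}
\item[(Q1)] The absolute and fiber-relative invariants of $V\times\PP^1$, with descendents and tautological classes, summed over the degree in the $V$ direction, are quasimodular forms for $\SL$. This is \cite[Theorem 2]{OPi1} combined with the product formula \cite{LQ}.

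\item[(Q2)] Fix a genus, a degree $k>0$, constraints and a tautological class. The absolute or $V$-relative invariants of $R$ in the classes $k\hat s+xf+v$, summed with weights $q^x\ee((v,z))$, give $\Delta^{-k/2}$ times an $E_8$ quasi-Jacobi form of index $k$ \cite[Theorem 3 and \S5.6]{OPi2}. At $z=0$ such a form is quasimodular for $\SL$.

\item[(Q3)] On $K3$, let $D$ consist of a tautological class and descendents of $1$, $f$, $\hat s$ and $pt$, with $p$ of them of the last two kinds. Then $\Delta\sum_h\langle D\rangle_{g,\hat s+hf}\,q^h$ is quasimodular of weight $2g+2p$ (\cite[Theorem 4, Proposition 29]{MPT} and \cite[\S4.6]{BOPY}).
\end{itemize}

In the relative case of (Q2) our tautological class may involve the contact points, so we recall how this case follows from the absolute one (cf.\ \cite{MP}). Allow the class to forget some unconstrained contacts of order one. Replace each remaining contact, of order $\mu$ and with constraint $\delta$, by an interior point carrying $\tau_{\mu-1}(i_*\delta)$. Apply the sum formula to $R\#(V\times\PP^1)$, with the new points on $V\times\PP^1$. One term is a nonzero multiple of the given series. In every other term, the relative invariants of $R$ are lexicographically smaller in degree, genus, number of interior points and number of remembered contacts. Induction and (Q1) finish the argument.

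A quasi-Jacobi form $J$ of index $k$ has the following property. For $\gamma\in\SL$ with bottom row $(c,c')$, and $y=c\tau+c'$,
\begin{equation}\label{qj}
J(\gamma\tau,z/y)=\ee\big(ckQ(z)/y\big)\sum_{i\ge0,\ l\in\Z}c^i\,y^l\,J_{il}(\tau,z),
\end{equation}
where the sum is finite and the holomorphic functions $J_{il}$ do not depend on $\gamma$. This comes from the transformation law of the almost holomorphic completion. Property \eqref{qj} is preserved by sums, by derivatives and by division by $\Delta$. It is also preserved by products, with indices adding.

\begin{lemma}\label{rigid}
If $k>1$ and $J=h(\tau)\,\Theta_2(k\tau,kz)$ satisfies \eqref{qj}, then $h=0$.
\end{lemma}

\begin{proof}
The function $\Theta_2(k\tau,kz)$ is a Jacobi form of index $k$ for $\Gamma_0(k)$. So for $\gamma\in\Gamma_0(k)$ and fixed $\tau$, the sum in \eqref{qj} is proportional to $\Theta_2(k\tau,kz)$ as a function of $z$. The bottom rows of $\Gamma_0(k)$ are Zariski dense in $\C^2$, so the same holds for every $\gamma$.

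For $\gamma\tau=-1/\tau$, the theta inversion formula shows that the sum is $(\tau/k)^8h(-1/\tau)\,\Theta_2(\tau/k,z)$. The series $\Theta_2(\tau/k,z)$ contains every Fourier mode $v\in L$, whereas $\Theta_2(k\tau,kz)$ contains only those in $kL$. Hence $h=0$.
\end{proof}

We also need the Hecke operator of \cite{EZ}. For $J$ of weight $w$ and index one, with Fourier coefficients $c(x,v)$, it is
\begin{equation}\label{hecke}
J|V_k=\frac1k\sum_{G\in\G_k}a^wJ(\tau_G,az)
=\sum_{x,v}\ \sum_{a\mid(k,x,v)}a^{w-1}c\Big(\frac{xk}{a^2},\frac va\Big)q^x\ee((v,z)).
\end{equation}
Suppose $J=F\Theta_2$, where $\Delta F$ is quasimodular of pure weight. Applying $V_k$ to the completion of $J$ shows that $J|V_k$ satisfies \eqref{qj}.

\begin{proof}[Proof of Theorem~\ref{mcf}]
The right side does not depend on the choice of the $\phi_a$ \cite[Corollary 3]{Bu}. This settles primitive classes. We use induction on the divisibility $k>1$ of $A$.

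\medskip\noindent
\emph{Step 1: reduction to four kinds of constraints.} By the divisor equation and the comparison of descendents with ancestors, it suffices to treat stable $(g,r)$ with all $j_i=0$ and arbitrary tautological $\alpha$; see \cite[\S3.3]{OPa2}. After a deformation we may take $A=k(\hat s+hf)$.

Let $W=\{s,f\}^\perp$. The difference of the two sides is a multilinear form in the $\gamma_i$, invariant under the monodromies fixing $s$ and $f$. These are Zariski dense in $O(W\otimes\C)$. By the first fundamental theorem of invariant theory, the form vanishes once all its complete contractions with $1$, $pt$, $f$, $A$ and the diagonal of $W$ vanish.

We may use the diagonal of $S$ in place of that of $W$. Contracting with it has the effect of pushing $\alpha$ forward along $\CM_{g,r}\to\CM_{g+1,r-2}$. This holds on both sides, and the exponent $2g-3+\sum\deg\gamma_i$ is unchanged. (Trading constraints for nodes in this way is an idea of \cite{ABPZ}.) So we may assume that each $\gamma_i$ is $1$, $pt$, $f$ or the curve class itself.

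\medskip\noindent
\emph{Step 2: modularity of the left side.} Fix such constraints $D$, with $i$ copies of $f$, and with $p$ constraints equal to $pt$ or to the curve class. They make sense for every class of fiber degree $k$, so $Z_2(D)$ is defined. Apply Proposition~\ref{sum}. The classes in $I$ restrict to zero on the components. Inserting the curve class therefore amounts to inserting fixed classes with coefficients linear in $x$ and $v$, and these coefficients act as derivatives. Only finitely many graphs occur. The degrees of the vertices on each $R_i$ add up to $k$. By (Q1) and (Q2), $Z_2(D)$ satisfies \eqref{qj}.

\medskip\noindent
\emph{Step 3: modularity of the right side.} Let $F=\sum_hN(h)q^h$, where $N(h)$ is the invariant of $\hat s+hf$ with the constraints $D$. By (Q3), $F$ has weight $2g+2p-12$.

For a class $A$ of fiber degree $k$, choose $\phi_a$ to send $A/a$ to $\hat s+(A^2/2a^2)f$ and $f$ to $(k/a)f$. The right side of the theorem becomes
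\[
k^i\sum_{a\mid A}a^{2g-3+2p}\,N(A^2/2a^2).
\]
If $A\in H_0$ is divisible by $a$, then so are exactly $(k/a)^2$ of the classes $A+\iota$. The value predicted for $Z_2(D)$ is therefore
\begin{equation}\label{pred}
k^{i+2}\,(F\Theta_2)|V_k ,
\end{equation}
because the remaining exponent $2g+2p-5$ is one less than the weight of $F\Theta_2$. So the predicted series satisfies \eqref{qj} as well.

\medskip\noindent
\emph{Step 4: comparison.} The divisibility of a class of fiber degree $k$ divides $k$. By induction, the two sides of the theorem can differ only on classes $kA'$ with $A'\cdot f=1$. By monodromy, the difference there is a function $\delta(A'^2/2)$. Hence
\[
Z_2(D)-k^{i+2}(F\Theta_2)|V_k=\Big(\sum_h\delta(h)q^{kh}\Big)\,\Theta_2(k\tau,kz).
\]
Lemma~\ref{rigid} gives $\delta=0$.
\end{proof}

\section{The Algebra of Relative Invariants}

Let $\K$ be the field of Puiseux series in $q$. Let $\D$ be the free supercommutative $\K$-algebra on the symbols $\tau_j(\delta)$, which are linear in $\delta\in H^*(V)$. In a symplectic $4$-manifold $X$ containing $V$ as a symplectic torus of square zero, $\tau_j(\delta)$ stands for the descendent of $i_*\delta$. The even generators are thus descendents of $[V]$ and of $pt$. For $D\in\D$ put
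\[
Z_X(D)=\sum_{A\cdot V=k}\langle D\rangle^\bullet_A\,q^{A^2/2k}.
\]
Here $\langle\ \rangle^\bullet$ is the \emph{ordinary} GW invariant of possibly disconnected curves, each of whose components has positive intersection with $V$. When $X$ has a summand $R$, we sum only over classes with a fixed $E_8$-component.

Relative invariants of degree $k$, with the same convention on components, lie in
\[
\A_k=\bigoplus_{\mu\vdash k}H^*(V^{\ell(\mu)};\K)^{\mathrm{Aut}\,\mu}.
\]
By the sum formula, the invariants of $V\times\PP^1$ relative to three fibers make $\A_k$ a supercommutative Frobenius algebra. Its nondegenerate form $\tr(xy)$ is the gluing pairing. Let $[X]\in\A_k$ be the relative invariant of $(X,V)$ without constraints. Let $[D]$ be that of $V\times\PP^1$ relative to one fiber, with constraints $D$. Then $D\mapsto[D]$ is a homomorphism, and
\begin{equation}\label{glue}
Z_X(D)=\tr([X][D]),\qquad Z_{X\#X'}(D)=\tr([X][X'][D]).
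\end{equation}

\begin{lemma}[cf.\ \cite{MP}]\label{onto}
The map $\D\to\A_k$ is surjective.
\end{lemma}

\begin{proof}
It suffices to work at $q=0$. Given a weighted partition $\{(\mu_i,\delta_i)\}$, let $D$ be the product of the $\tau_{\mu_i-1}(\delta_i)$ over the parts other than $(1,1)$. Consider a component of degree $k'$ and genus $g$, with $\ell$ contacts and $r$ marked points. It contributes only if $\sum\mu_i=k'+g+\ell+r-2$, the sum being over its marked points.

If $r=0$, the component yields a part $(1,1)$. If $r>0$, then $k'\le\sum\mu_i$. Equality holds only for $g=0$ and $\ell=r=1$, and then the integral is $1/k'!$. So $[D]$ is a nonzero multiple of the given partition, plus partitions with more parts $(1,1)$.
\end{proof}

Let $\Sigma:V^\ell\to V$ be the map $y\mapsto\sum\mu_iy_i$. For $\delta\in H^1(V)$, forgetting the marked point shows that $\tau_0(\delta)$ acts as cup product with $\Sigma^*\delta$. So for a suitably ordered basis of $H^1(V;\Z)$, the element
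\[
\omega=[\tau_0(\delta_1)\tau_0(\delta_2)]
\]
acts as cup product with $\Sigma^*(pt)$.

Let $\mathsf R(z)=\sum_v\mathsf R_v\,\ee((v,z))$ be the relative invariant of $R$, weighted as in (Q2). Let $\mathsf T$ be the operator that sweeps a cycle in $V^\ell$ by the diagonal action of $V$, and put
\[
\rho(z)=\sum_v\rho_v\,\ee((v,z))=k^{-2}\,\mathsf T\,\mathsf R(z).
\]
Since $\mathrm{Pic}(R)$ is discrete, each coefficient of $\mathsf R$ is a cycle in a fiber of $\Sigma$. Its sweep meets that fiber in $k^2$ translates of the cycle. Hence $\mathsf R=\omega\rho$.

\begin{prop}\label{trace}
For $D\in\D$ we have $Z_n(D)=k^{2n-2}\tr\big(\omega\,[D]\,\rho(z_1)\cdots\rho(z_n)\big)$.
\end{prop}

\begin{proof}
The right side equals $\tr\big([D]\,\mathsf T\mathsf R(z_1)\cdots\mathsf T\mathsf R(z_{n-1})\,\mathsf R(z_n)\big)$. This is the formula of Proposition~\ref{sum}, except that it includes disconnected graphs. Each connected component of a graph defines a class on the space $V^{n-1}$ of translations, and that class has finite support. Since $n\ge2$, the product of two such classes is zero.
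\end{proof}

For $k=1$, a dimension count shows that $\A_1$ is $H^*(V;\K)$ with the cup product. Here $\omega$ is the point class, and \cite[Section 7]{L2} and \cite{BL} give
\begin{equation}\label{one}
[\tau_0(pt)]=P+\omega,\qquad \rho(z)=\Delta^{-1/2}\,\Theta_1(\tau,z).
\end{equation}
Let $\chi_1:\D\to\K$ be the residue character of $\A_1$. By Proposition~\ref{trace} and (Q3), $\chi_1(\tau_j(pt))$ and $\chi_1(\tau_j([V]))$ are quasimodular of weights $2j+4$ and $2j$.

\section{Mapping Tori}

Let $\sigma$ be an area-preserving diffeomorphism of a closed surface $C$ of genus $h\ge1$. Call $\sigma$ \emph{admissible} if it has a fixed point and none of its eigenvalues $\zeta_1^{\pm1},\dots,\zeta_h^{\pm1}$ on $H_1(C)$ equals $1$. As in \cite{IP1}, let $Y_\sigma$ be the product of its mapping torus with a circle. The fixed point gives a symplectic torus $V$ of square zero. The classes $C$ and $V$ span $H_2(Y_\sigma;\Q)$, and the class $kC+jV$ has weight $q^j$.

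The manifold $Y_\sigma$ is the symplectic sum of a cycle of copies of $C\times\PP^1$, with one gluing twisted by $\sigma$. We compute with this decomposition, following the treatment of elliptic curves in \cite{OPi1}; compare \cite{Bl} for bielliptic surfaces.

\begin{lemma}\label{fock}
Fix $h$, $k$ and a monomial $D$ in the even generators. Then $Z_{Y_\sigma}(D)$ is given, for all admissible $\sigma$, by one series in $\C[\zeta_1^{\pm1},\dots,\zeta_h^{\pm1}][[q]]$. Its Taylor coefficients in the variables $\log\zeta_i$ are quasimodular forms for $\SL$.
\end{lemma}

\begin{proof}
Since $Y_\sigma$ is aspherical, descendents equal ancestors. Put the point constraints on different copies of $C\times\PP^1$. By the product formula, a stable vertex in the sum formula carries a GW class of $C$ times a class of $\PP^1$ relative to $0$ and $\infty$. The latter vanishes unless the vertex has a point constraint. In that case it is a double ramification cycle, which is polynomial in the signed contact orders \cite[\S1.2]{OPi1}. The unstable vertices are covers of the lines $\{c\}\times\PP^1$ totally ramified at both ends.

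Take the Fock space of the operators $p_w(\gamma)$, for $w\ne0$ and $\gamma\in H^*(C)$, with $[p_w(\gamma),p_{-w}(\gamma')]=w\int\gamma\gamma'$. Let $E$ be its energy operator. The sum over graphs in which every component has a stable vertex is a finite sum of ratios
\begin{equation}\label{str}
\Str(\sigma q^EO_1\cdots O_r)\big/\Str(\sigma q^E).
\end{equation}
Each $O_i$ is a finite sum of operators
\[
\sum_{w_1+\dots+w_t=0}\Pi(w)\,{:}\,p_{w_1}(\gamma_1)\cdots p_{w_t}(\gamma_t)\,{:}
\]
with $\Pi$ a polynomial. By monodromy, $O_i$ commutes with $\mathrm{Sp}(2h,\Z)$, and hence with $\mathrm{Sp}(2h,\C)$. So we may diagonalize $\sigma$, and the coefficients of \eqref{str} are Laurent polynomials in the $\zeta_i$. The connected invariants, and therefore $Z_{Y_\sigma}(D)$, are polynomials in such ratios. It remains to treat the Taylor coefficients of \eqref{str}.

The even classes give two free bosons. Each symplectic pair $\gamma,\gamma'$ of eigenvectors gives a pair of charged fermions, by $p_w(\gamma)=wb_w$ and $p_w(\gamma')=c_w$. We may adjoin the zero modes $b_0,c_0$ without changing \eqref{str}. Indeed, $b_0$ never occurs, so terms containing $c_0$ have no trace. Then $O_i$ is the zero mode of a differential polynomial in the fields, of charge zero for each pair.

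By the boson--fermion correspondence \cite{Kac}, such a polynomial in a fermion pair is a differential polynomial in one free boson. The zero mode of this boson is the charge $\nu\in\Z+\frac12$. For fixed charges, Wick's theorem writes the normalized bosonic trace as a sum over graphs with balanced integer weights $w$. The edges carry factors $w/(1-q^w)$ times polynomials, and loops give Eisenstein series. Such sums are quasimodular \cite[\S1.3 and Appendix A]{OPi1}, and they depend polynomially on the charges.

Summing over the charges, we find that \eqref{str} is a polynomial with quasimodular coefficients in the functions $\theta^{(l)}(\zeta_i)/\theta(\zeta_i)$. Here $\theta=\sum_\nu(-1)^{\nu-1/2}\zeta^\nu q^{\nu^2/2}$, and the derivatives are taken in $\log\zeta$. The Laurent coefficients of these functions in $\log\zeta$ are quasimodular.
\end{proof}

\begin{lemma}\label{degone}
For $k=1$ and $\sigma$ admissible, $\chi_1([Y_\sigma])=\prod_{i=1}^h\varphi(1,\zeta_i)$.
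\end{lemma}

\begin{proof}
Without a point constraint no stable vertex contributes, so $Z_{Y_\sigma}(1)=0$. By \eqref{one}, it follows that $\chi_1([Y_\sigma])=Z_{Y_\sigma}(\tau_0(pt))$. This counts curves of genus $2h$. A contributing graph has one stable vertex, of degree one over $C$, and $p$ loops. The vertex has genus $2h-p\ge h$, so $p\le h$. Suppose that the $i$-th loop has contact order $w_i$ and runs $j_i$ times around the cycle. It contributes the factor $w_iq^{w_ij_i}$ and the condition $y_i=\sigma^{j_i}x_i$ on its two contact points.

Deform $C\times\PP^1$ to $\PP(\OO\oplus\mathcal L)$, with $\mathcal L\in\mathrm{Jac}(C)$ generic. The contact points must then lie in the fiber over $\mathcal L$ of the map
\[
C^{2p}\to\mathrm{Jac}(C),\qquad (x,y)\mapsto\sum w_i(x_i-y_i).
\]
For $p<h$, this fiber misses the locus $y_i=\sigma^{j_i}x_i$, by dimension. For $p=h$ the fiber is smooth, of the expected dimension. Over its general points there is a single unobstructed map, namely the meromorphic section of $\mathcal L$ with that divisor which passes through the given point. So the vertex contributes the degree of
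\[
C^h\to\mathrm{Jac}(C),\qquad x\mapsto\sum w_i(x_i-\sigma^{j_i}x_i).
\]
The total is therefore the Pontryagin power $\beta^h/h!$ of the class
\[
\beta=\sum_{w,j\ge1}w^3q^{wj}\,(1-\sigma^j)_*[C]\ \in\ \Lambda^2H_1(C)[[q]].
\]
Its coefficients are polynomial in $\sigma$, so we may take $\sigma$ diagonal in a symplectic basis $\gamma_i,\gamma_i'$. Then $\beta=\sum_i\varphi(1,\zeta_i)\,\gamma_i\wedge\gamma_i'$ by \eqref{phi}, and the lemma follows.
\end{proof}

\section{The Characters $\chi_G$}

The triples $G\in\G_k$ correspond to the lattices
\[
\Lambda_G=\tfrac1a(\Z+\Z\tau_G)
\]
that contain $\Lambda=\Z+\Z\tau$ with index $k$. So $\SL$ acts on $\G_k$. The orbit of $G$ is determined by the group $\Lambda_G/\Lambda$, and every orbit contains a triple $(e,0,\ell)$.

Let $\F\subset\K$ be the field generated by $E_2$ and the modular forms of all levels. The group $\SL$ acts on $\F$ by fixing $E_2$ and applying the slash operator to modular forms. Call a function $\G_k\to\F$ \emph{equivariant} if it commutes with the two actions. An example is $F(\Lambda_G):=a^wF(\tau_G)$, for $F$ quasimodular of level one and weight $w$.

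Define a character $\chi_G$ of $\D$ by sending the odd generators to zero and setting
\[
\chi_G(\tau_j(pt))=\chi_1(\tau_j(pt))(\Lambda_G),\qquad
\chi_G(\tau_j([V]))=k\,\chi_1(\tau_j([V]))(\Lambda_G).
\]
These values are equivariant. The characters are distinct, because the series $a^4P(\tau_G)$ are distinct.

For a unitary character $\psi$ of $\Lambda_G$, let
\[
\varphi(\psi)=\frac{6}{(2\pi)^4}\sum_{0\ne\lambda\in\Lambda_G}\frac{1-\psi(\lambda)}{\lambda^4}.
\]
Let $\Phi_G(\zeta)$ be the product of $\varphi(\psi)$ over the $k$ characters with $\psi(1)=1$ and $\psi(\tau)=\zeta$. Its $q$-coefficients are Laurent polynomials in $\zeta$. Let $\Pi_G$ be the product over the $k-1$ nontrivial characters of $\Lambda_G/\Lambda$. Then $\Pi_G$ is equivariant. Since $a\tau=d\tau_G-b$,
\begin{equation}\label{Pi}
\Pi_G=k^2a^{4k-4}\,\Delta(\tau_G)\,\Psi_G(\tau_G)^2.
\end{equation}

\begin{lemma}\label{taylor}
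The Taylor coefficients of $\Phi_G$ in $\log\zeta$ lie in $\F$ and are equivariant.
\end{lemma}

\begin{proof}
Write $u=u_1+u_2\tau$ with $u_1,u_2$ real. Let $\hat\Phi_G(u)$ be the product of $\varphi(\psi)$ over the characters with $\psi(1)=\ee(-u_2)$ and $\psi(\tau)=\ee(u_1)$. This is a homogeneous function of $(u,\Lambda,\Lambda_G)$. So under $(\tau,u)\mapsto(\gamma\tau,u/y)$, with $y=c\tau+c'$, the functions $\hat\Phi_G$ are permuted with weight $4k$.

By Kronecker's formula \cite[Chapter VIII]{W}, $\hat\Phi_G$ is a polynomial in $u_2$ whose coefficients are meromorphic in $u$. Its constant term is $\Phi_G(\ee(u))$. The transformation law is thus an identity of polynomials in $u_2$, in which $u_2$ is sent to $yu_2-cu$. Put $u_2=cu/y$ and expand in $u$. The coefficients of $u^l$ in the $\Phi_G(\ee(u))$ are then permuted with weight $4k+l$, up to a polynomial in $c/y$ without constant term. This says that they are quasimodular for $\Gamma(k)$ and equivariant.
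\end{proof}

\begin{prop}\label{blocks}
For every $G\in\G_k$ the following hold.
\begin{itemize}
\item[(a)] $\chi_G$ is the residue character of a local factor $\varepsilon_G\A_k$ of $\A_k$, with idempotent $\varepsilon_G$. The element $\omega\varepsilon_G$ equals $k\big([\tau_0(pt)]-P(\Lambda_G)\big)\varepsilon_G$, and $\A_k$ acts on it through $\chi_G$.
\item[(b)] $c_G:=\tr(\omega\varepsilon_G)$ equals $k/\Pi_G$.
\item[(c)] $\chi_G([Y_\sigma])=\prod_i\Phi_G(\zeta_i)$ for all admissible $\sigma$.
\end{itemize}
\end{prop}

\begin{proof}
For $k=1$ this is \eqref{one} and Lemma~\ref{degone}. We show that the statement propagates along $\SL$-orbits, and from $(e,0,1)$ to $(e,0,\ell)$. That suffices, by the chain
\[
(1,0,1)\ \Rightarrow\ (1,0,e)\ \Rightarrow\ (e,0,1)\ \Rightarrow\ (e,0,\ell)\ \Rightarrow\ \text{all }G.
\]

\noindent\emph{Step 1: orbits.} By (Q1), the algebra $\A_k$, its trace and its generators are defined over the fixed field of $\SL$. So (a) and (b) pass along orbits, and the idempotents are permuted.

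The odd generators are nilpotent, so by Lemma~\ref{onto} the idempotent $\varepsilon_G$ is a polynomial over $\F$ in the even generators. By (a), $\omega\varepsilon_G=[D_G]$ for another such polynomial $D_G$. Hence
\begin{equation}\label{DG}
c_G\,\chi_G([Y_\sigma])=Z_{Y_\sigma}(D_G).
\end{equation}
The admissible $\sigma$ that fix a disk pointwise are Zariski dense in $\mathrm{Sp}(2h,\C)$. By Lemma~\ref{fock}, statement (c) for these $\sigma$ is therefore equivalent to an identity of series in the $\zeta_i$, and it implies (c) for all admissible $\sigma$. Expand this identity in the $\log\zeta_i$ and let $\SL$ act on the coefficients. By Lemmas~\ref{fock} and~\ref{taylor}, we obtain (c) on the whole orbit.

\medskip\noindent
\emph{Step 2: multiple fibers.} Let $G'=(e,0,1)$, $G=(e,0,\ell)$ and $k=e\ell$, with $\ell\ge2$. Let $N=(\PP^1\times E)/\Z_\ell$, where $\Z_\ell$ rotates $\PP^1$ and acts freely on the elliptic curve $E$ by translations. The surface $N$ contains a regular fiber $f$ and a reduced multiple fiber $V$, with $[f]=\ell[V]$. The pair $(N,V)$ deforms to $(V\times\PP^1,V)$.

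Form sums $N\#X$ along $f$. Their invariants can be computed in two ways: in $\A_k$, using $f$, or in $\A_e$ with parameter $\tau/\ell$, using $V$. Identify the two algebras $\D$ by the covering $f\to V$. Then $\chi_G$ corresponds to $\chi_{G'}$, and \eqref{glue} gives
\[
\tr_k([N][D])=\tr_e([D]),\qquad \tr_k([N][X][D])=\tr_e([N\#X][D]).
\]
By Lemma~\ref{onto} and nondegeneracy, there is a surjection $\pi:\A_k\to\A_e$ of $\D$-algebras whose kernel is the annihilator of $[N]$. It satisfies
\[
\pi(\omega)=\ell\omega,\qquad\pi[X]=[N\#X],\qquad\chi_G=\chi_{G'}\circ\pi .
\]

Now $N\#N$ is a mapping torus $Y_\sigma$. Its fiber consists of two spheres joined by $\ell$ tubes, and each $\ell$-th root of unity other than $1$ occurs twice as an eigenvalue. So (c) for $G'$ gives
\[
\chi_G([N])=\prod_{\zeta^\ell=1,\ \zeta\ne1}\Phi_{G'}(\zeta)=\Pi_G/\Pi_{G'}\ne0 .
\]
Thus $[N]$ is a unit in the local factor of $\chi_G$, and $\pi$ maps that factor isomorphically onto the factor of $\chi_{G'}$. This proves (a). It also gives
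\begin{equation}\label{cN}
\chi_G([N])\,c_G=\ell\,c_{G'},
\end{equation}
which proves (b).

Finally, let $\sigma$ fix a disk. Then $N\#Y_\sigma=Y_{\tilde\sigma}$, whose fiber is a sphere with $\ell$ copies of $C$ attached. The map $\tilde\sigma$ permutes the copies cyclically, and $\tilde\sigma^\ell$ acts as $\sigma$ on each. Its eigenvalues are all the $\ell$-th roots of those of $\sigma$. Hence
\[
\chi_G([Y_\sigma])=\prod_i\ \prod_{\zeta^\ell=\zeta_i}\Phi_{G'}(\zeta)=\prod_i\Phi_G(\zeta_i).
\]
By Step 1 this proves (c).
\end{proof}

\begin{prop}
Formulas \eqref{F1}, \eqref{F2} and \eqref{F3} hold with $\lambda_G=\chi_G(\rho_0)$.
\end{prop}

\begin{proof}
Formula \eqref{F3} follows from Proposition~\ref{blocks}(b) and \eqref{Pi}.

Let $D$ be a monomial in the even generators. In degree one, its $K3$ series is $\chi_1(D)/\Delta$. Theorem~\ref{mcf}, rewritten as in \eqref{pred} and \eqref{hecke}, gives
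\[
Z_2(D)=k\sum_G\chi_G(D)\,\frac{\Theta_2(\tau_G,az)}{a^4\Delta(\tau_G)}.
\]
If $D$ contains an odd generator, both sides vanish, because $H^3(K3)=0$. Compare with Proposition~\ref{trace}. By Lemma~\ref{onto} and nondegeneracy,
\begin{equation}\label{rr}
\omega\,\rho(z_1)\rho(z_2)=\sum_G\frac{\Theta_1(\tau_G,az_1)\,\Theta_1(\tau_G,az_2)}{k\,c_G\,a^4\Delta(\tau_G)}\ \omega\varepsilon_G .
\end{equation}
Multiplying by $\varepsilon_G$ and comparing Fourier coefficients yields \eqref{F2} and
\begin{equation}\label{eig}
\chi_G(\rho(z))=\lambda_G\,\Theta_1(\tau_G,az).
\end{equation}
By \eqref{rr}, the other local factors of $\A_k$ do not contribute to Proposition~\ref{trace} when $n\ge2$. That proposition and \eqref{eig} now give \eqref{F1}.
\end{proof}

\section{Determination of the Signs}

Theorem~\ref{main} is now proved for even $n$. It remains to show \eqref{F4}.

\begin{lemma}\label{orbit}
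The sign $s_G$ is constant on $\SL$-orbits.
\end{lemma}

\begin{proof}
By (Q2), the element $\Delta^{k/2}\rho(0)$ is defined over the fixed field of $\SL$. By \eqref{eig}, $\Delta^{k/2}\lambda_GE_4(\tau_G)$ is therefore equivariant. It equals
\[
\frac{s_G}{k}\,E_4(\Lambda_G)\,\kappa_G\prod_{\{\psi,\psi^{-1}\},\ \psi^2\ne1}\varphi(\psi),
\qquad
\kappa_G=(-1)^{bd}\Delta^{k/2}\Big(\frac{1}{\Delta(\Lambda_G)}\prod_{\psi\text{ of order }2}\varphi(\psi)\Big)^{1/2}.
\]
Here $\psi$ runs over characters of $\Lambda_G/\Lambda$, and the root has positive leading coefficient in $\ee(\tau_G)$. We must check that $\kappa_G$ is equivariant. There are zero, one or three characters of order two.

If there are none, then $k$ is odd and $\kappa_G=(-1)^b\eta(\tau)^{12k}a^{-6}\eta(\tau_G)^{-12}$. The multiplier of $\eta^{12}$ is the sign character of $\mathrm{SL}_2(\Z/2)$. The value of that character on $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ is $(-1)^b$, so $\kappa_G$ is equivariant.

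In the other cases $k$ is even. The classical identity $\varphi(1,-1)=4\eta(2\tau)^{16}/\eta(\tau)^8$ shows that $\varphi(1,-1)/\Delta$ is the square of $2\eta(2\tau)^8/\eta(\tau)^{16}$. This form has trivial multiplier on $\Gamma_0(2)$, so it defines an equivariant root. Its transforms to the characters $(-1,\pm1)$ have leading terms $\pm q^{-1/2}/8$. If there is one character of order two, it is $(1,-1)$ for $d$ even and $(-1,(-1)^b)$ for $d$ odd. In both cases the sign of the leading term is $(-1)^{bd}$. If there are three, then $d$ is even and the root in $\kappa_G$ is the constant $1/32$.
\end{proof}

Write $s(e,\ell)$ for the sign of $(e,0,\ell)$. Lemma~\ref{orbit} gives $s(e,\ell)=s(\ell,e)$.

\begin{lemma}\label{step}
We have $s(e,\ell)=s(e,1)$ for $\ell$ odd, and $s(e,\ell)=s(e,2)$ for $\ell$ even.
\end{lemma}

\begin{proof}
Assume $\ell\ge3$. Put $r=\gcd(\ell,2)$ and $\ell'=\ell/r$. Let $\sigma$ act on the curve $y^2=x^\ell+1$ by $x\mapsto\ee(1/\ell)x$. Its eigenvalues are the $\ell$-th roots of unity other than $\pm1$, each occurring once. The surface $Y=Y_\sigma$ is elliptic, with three multiple fibers of multiplicities $\ell,\ell,\ell'$. Let $V$ be the first and $V'$ the third, so that $[V']=r[V]$ rationally.

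Let $X$ be a relatively minimal elliptic surface over $\PP^1$ with Euler number $12$ and two multiple fibers, both of multiplicity $\ell$. All such surfaces are deformation equivalent through elliptic surfaces \cite[Chapter I, Theorem 7.6]{FM}. We decompose $X$ in two ways.

Start with the degeneration of $R$ to $R\cup(E\times\PP^1)$. Two logarithmic transformations on the second component give $X=R\#_fN$.

For the second decomposition, first make a base change of order $\ell'$. Near the node, the base becomes the quotient of $\{xy=u\}$ by $\Z_{\ell'}$. Pull the fibration back to $\{xy=u\}$, and divide by $\Z_{\ell'}$, now acting also by a translation of order $\ell'$ on the fibers. This is a moderate degeneration in the sense of \cite{Kaw}. On the central fiber it performs a logarithmic transformation on each side. After two more logarithmic transformations of order $\ell$, the central fiber is the union of $Y$ with a Halphen surface along $V'$. It is projective with $H^2(\OO)=0$, so the family is projective. A Halphen surface with its reduced multiple fiber is a blow-up of $\PP^2$ at nine points of a cubic, so it deforms to $R$ with a regular fiber. Hence $X=R\#_{V'}Y$.

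Consider $G=(e,0,\ell)$, $G''=(e,0,r)$ and $G'=(e,0,1)$, with parameters $\tau$, $\tau/\ell'$ and $\tau/\ell$ respectively. They define the same character of $\D$. Choose one polynomial $D$ in the even generators that represents all three idempotents. Evaluate $Z_X(D)$, summing only over the classes of fiber degree $e\ell$ on a fixed line parallel to $\Q f$. In either decomposition, such a line corresponds to at most one vector $v\in E_8$.

By \eqref{eig} and \eqref{cN}, the first decomposition gives either $0$ or $\lambda_G\,\ell\,c_{G'}$, and the nonzero value occurs for $v=0$. By \eqref{eig} and Proposition~\ref{blocks}(c), the second gives either $0$ or
\[
\lambda_{G''}\tr\big(\omega\varepsilon_{G''}[Y]\big)
=\lambda_{G''}\;r\,c_{G'}\prod_{\zeta^\ell=1,\ \mathrm{Im}\,\zeta>0}\Phi_{G'}(\zeta).
\]
The two nonzero values must agree. Each $\Phi_{G'}(\zeta)$ has positive leading coefficient, so $s_G=s_{G''}$.
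\end{proof}

\begin{prop}
For every $G$ we have $s_G=1$.
\end{prop}

\begin{proof}
By Lemmas~\ref{orbit} and~\ref{step}, it suffices to treat $s(1,1)$, $s(1,2)$ and $s(2,2)$. The first is $1$ by \eqref{one}. For the other two we apply Proposition~\ref{reduce} with $n=3$.

Let $S$ be a double cover of $\PP^1\times\PP^1$ branched along a smooth curve of bidegree $(4,6)$. One ruling makes $S$ an elliptic surface deformation equivalent to $E(3)$. The other gives a base point free pencil of genus two curves, whose class $B$ has $B^2=0$ and $B\cdot f=2$. Choose the branch curve bitangent to a line of the first ruling. The corresponding elliptic fiber splits into two curves that each meet $B$ once, so $B$ has $e=1$.

A general point lies on exactly one member of the pencil, which is smooth and counts once. Thus $\langle pt\rangle_B=1$. Proposition~\ref{reduce} gives $\langle pt\rangle_B=s(1,2)$, so $s(1,2)=1$.

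Next take $A=2B-f$. It has $k=4$, $e=2$, $j$ odd and $A^2=-8$. Since $B$ is nef and $A\cdot B<0$, the class $A$ contains no curve, so its invariant with $m=0$ vanishes. In Proposition~\ref{reduce}, the terms with $a=1$ are zero, because $\Psi_G/\Delta$ has no pole for these $G$. The series $\Psi_{(2,0,2)}$ and $\Psi_{(2,1,2)}$ both have leading term $1/128$, and they enter with opposite phases. Hence $s(2,2)=s_{(2,1,2)}$. The triple $(2,1,2)$ lies in the orbit of $(1,0,4)$, and $s(1,4)=s(1,2)=1$.
\end{proof}

This proves \eqref{F4} and completes the proof of Theorem~\ref{main}.

\begin{thebibliography}{KMPS}

\bibitem[ABPZ]{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande and D. Zvonkine, {\em Gromov--Witten theory of complete intersections via nodal invariants}, J. Topol. {\bf 16} (2023).

\bibitem[BB]{BB} Y. Bae and T.-H. Buelles, {\em Curves on K3 surfaces in divisibility two}, arXiv:2006.00862.

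\bibitem[Bl]{Bl} T. Blomme, {\em Gromov--Witten invariants of bielliptic surfaces}, arXiv:2401.01627.

\bibitem[BC]{BC} T. Blomme and F. Carocci, {\em Multiple cover formulas for abelian surfaces via correlated invariants}, arXiv:2512.08357.

\bibitem[BL]{BL} J. Bryan and N. C. Leung, {\em The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. {\bf 13} (2000).

\bibitem[BOPY]{BOPY} J. Bryan, G. Oberdieck, R. Pandharipande and Q. Yin, {\em Curve counting on abelian surfaces and threefolds}, Algebr. Geom. {\bf 5} (2018).

\bibitem[BP]{BP} J. Bryan and R. Pandharipande, {\em The local Gromov--Witten theory of curves}, J. Amer. Math. Soc. {\bf 21} (2008).

\bibitem[Bu]{Bu} T.-H. Buelles, {\em Gromov--Witten classes of K3 surfaces}, arXiv:1912.00389.

\bibitem[Do]{Do} N. Dorey, {\em An elliptic superpotential for softly broken $N=4$ supersymmetric Yang--Mills theory}, JHEP 07 (1999), 021.

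\bibitem[EZ]{EZ} M. Eichler and D. Zagier, {\em The theory of Jacobi forms}, Birkh\"auser, 1985.

\bibitem[FM]{FM} R. Friedman and J. Morgan, {\em Smooth four-manifolds and complex surfaces}, Springer, 1994.

\bibitem[IP1]{IP1} E. Ionel and T. Parker, {\em Gromov invariants and symplectic maps}, Math. Ann. {\bf 314} (1999).

\bibitem[IP2]{IP2} E. Ionel and T. Parker, {\em The symplectic sum formula for Gromov--Witten invariants}, Ann. of Math. {\bf 159} (2004).

\bibitem[Kac]{Kac} V. Kac, {\em Vertex algebras for beginners}, 2nd ed., Amer. Math. Soc., 1998.

\bibitem[Kaw]{Kaw} Y. Kawamata, {\em Moderate degenerations of algebraic surfaces}, Lecture Notes in Math. {\bf 1507}, Springer, 1992.

\bibitem[KMPS]{KMPS} A. Klemm, D. Maulik, R. Pandharipande and E. Scheidegger, {\em Noether--Lefschetz theory and the Yau--Zaslow conjecture}, J. Amer. Math. Soc. {\bf 23} (2010).

\bibitem[KT]{KT} M. Kool and R. Thomas, {\em Reduced classes and curve counting on surfaces I: theory}, Algebr. Geom. {\bf 1} (2014).

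\bibitem[L1]{L1} J. Lee, {\em Family Gromov--Witten invariants for K\"ahler surfaces}, arXiv:math/0209402.

\bibitem[L2]{L2} J. Lee, {\em Counting curves in elliptic surfaces by symplectic methods}, arXiv:math/0307358.

\bibitem[LL]{LL} J. Lee and N. C. Leung, {\em Yau--Zaslow formula on K3 surfaces for non-primitive classes}, Geom. Topol. {\bf 9} (2005).

\bibitem[LQ]{LQ} Y.-P. Lee and F. Qu, {\em A product formula for log Gromov--Witten invariants}, J. Math. Soc. Japan {\bf 70} (2018).

\bibitem[LR]{LR} A.-M. Li and Y. Ruan, {\em Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. {\bf 145} (2001).

\bibitem[Li]{Li} J. Li, {\em A degeneration formula of GW-invariants}, J. Differential Geom. {\bf 60} (2002).

\bibitem[LT]{LT} J. Li and G. Tian, {\em Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. {\bf 3} (1999).

\bibitem[Lo]{Lo} M. L\"onne, {\em Monodromy groups of regular elliptic surfaces}, arXiv:math/0006231.

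\bibitem[MP]{MP} D. Maulik and R. Pandharipande, {\em A topological view of Gromov--Witten theory}, Topology {\bf 45} (2006).

\bibitem[MPT]{MPT} D. Maulik, R. Pandharipande and R. Thomas, {\em Curves on K3 surfaces and modular forms}, J. Topol. {\bf 3} (2010).

\bibitem[OPa1]{OPa1} G. Oberdieck and R. Pandharipande, {\em Curve counting on $K3\times E$, the Igusa cusp form $\chi_{10}$, and descendent integration}, in K3 surfaces and their moduli, Birkh\"auser, 2016.

\bibitem[OPa2]{OPa2} G. Oberdieck and R. Pandharipande, {\em The multiple cover formula for K3 and abelian surfaces}, arXiv:2605.30008.

\bibitem[OPi1]{OPi1} G. Oberdieck and A. Pixton, {\em Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. {\bf 213} (2018); numbering as in arXiv:1706.10100.

\bibitem[OPi2]{OPi2} G. Oberdieck and A. Pixton, {\em Gromov--Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations}, Geom. Topol. {\bf 23} (2019); numbering as in arXiv:1709.01481.

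\bibitem[PT]{PT} R. Pandharipande and R. Thomas, {\em The Katz--Klemm--Vafa conjecture for K3 surfaces}, Forum Math. Pi {\bf 4} (2016).

\bibitem[W]{W} A. Weil, {\em Elliptic functions according to Eisenstein and Kronecker}, Springer, 1976.

\end{thebibliography}
\end{document}
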